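\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{coro1}{Corollary 1}
\newtheorem*{coro2}{Corollary 2}
\newtheorem*{coro3}{Corollary 3}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
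\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\title{Capacitary boundary layers and the remainder in Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the remainder in Weyl's law for the Dirichlet-Laplacian on an arbitrary open set with finite measure. At every energy, the remainder is bounded by the capacitary volume of a boundary layer one wavelength thick, and its mean value is bounded from below by the same quantity. The constants depend on the dimension only. In particular, we remove the logarithm from Courant's remainder estimate on Lipschitz sets, for both Dirichlet and Neumann conditions. We also characterize the order of the remainder for fractal boundaries, and show that a positive proportion of the eigenvalues of every such open set satisfy P\'olya's inequality.
\end{abstract}

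\maketitle

\begin{center}
\begin{minipage}{10cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Boundary layers VS. Weyl}
Let $N\ge2$ and let $\Omega\subseteq\R^N$ be a nonempty open set with finite measure. We denote by $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ the eigenvalues of its Dirichlet-Laplacian, and consider the {\it counting function} and the {\it remainder}
\[
\cN_\Omega(\Lambda)=\#\{k\,:\,\lambda_k(\Omega)<\Lambda\},\qquad
\cR_\Omega(\Lambda)=\rho_N\,|\Omega|\,\Lambda^\frac N2-\cN_\Omega(\Lambda).
\]
Here $\rho_N=\omega_N/(2\pi)^N$ and $\omega_N$ is the volume of the unit ball. Weyl's law states that $\cR_\Omega(\Lambda)=o(\Lambda^{N/2})$, and it needs no further assumption on $\Omega$, see \cite{Roz}. We ask which geometric feature of $\Omega$ decides the actual size of $\cR_\Omega$.

The classical candidate is the volume of the layer
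\[
\Omega_r=\{x\in\Omega\,:\,\dist(x,\partial\Omega)\le r\},
\]
with $r$ equal to the wavelength $1/\sqrt\Lambda$. The bracketing method introduced by Courant \cite{Cou} in 1920 gives
\begin{equation}
\label{courant}
|\cR_\Omega(\Lambda)|\le C_N\,\Lambda^\frac{N-1}{2}\int_0^{\sqrt\Lambda}|\Omega_{1/t}|\,dt,
\end{equation}
see \cite{NS}. This estimate has two defects.

The first is that all the scales above the wavelength contribute. On a Lipschitz set, \eqref{courant} yields $O(\Lambda^{(N-1)/2}\log\Lambda)$, while the expected order is $\Lambda^{(N-1)/2}$. For smooth sets, the logarithm was removed by Seeley \cite{See} and Pham The Lai \cite{Pha} through the wave equation, and Ivrii \cite{Iv1} found the second term under a condition on the billiard flow. The regularity needed to remove the logarithm was later lowered to somewhat more than $C^1$, see \cite{Iv2}. On Lipschitz sets, Frank and Larson \cite{FL} proved two-term asymptotics for the Riesz means of every positive order. For the counting function itself, to the best of our knowledge it has remained open whether the logarithm can be removed.

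The second defect is that $|\Omega_r|$ is not the right quantity. Removing points from $\Omega$ may increase it enormously, with no effect on the spectrum. This is one of the obstacles in the {\it Weyl--Berry problem}, which asks for the ``dimension'' of $\partial\Omega$ that can be read from the growth of $\cR_\Omega$. Berry \cite{Berry} proposed the Hausdorff dimension, and this was disproved by Brossard and Carmona \cite{BC}. The Minkowski dimension gives an upper bound (see Lapidus \cite{Lap}), but not a lower one. We refer to \cite{LP,MV} for further counter-examples; the relevance of capacity to this problem was pointed out in \cite{BC,MV}.

For the {\it first} eigenvalue, the same removability problem has a complete solution. Let $\capa(\,\cdot\,;E)$ be the $2$-capacity relative to an open set $E$, and consider the ratio
\[
\gamma_\Omega(x,r)=\frac{\capa\big(\overline{B_r(x)}\setminus\Omega;B_{2r}(x)\big)}{\capa\big(\overline{B_r(x)};B_{2r}(x)\big)}\in[0,1].
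\]
For $0<\gamma<1$, the {\it capacitary inradius} $R_{2,\gamma}(\Omega)$ is the supremum of those $r$ such that $\gamma_\Omega(x,r)\le\gamma$ for some $x$. Maz'ya and Shubin \cite{MS} and, in this formulation and for all the $L^p$ Poincar\'e constants with $p\le N$, Bozzola and Brasco \cite{BB} proved that
\[
c_{N,\gamma}\,R_{2,\gamma}(\Omega)^{-2}\le\lambda_1(\Omega)\le C_{N,\gamma}\,R_{2,\gamma}(\Omega)^{-2},
\]
see also \cite{BBB} for recent higher order results. Thus the {\it smallest values} of $\gamma_\Omega(\cdot,r)$ locate the bottom of the spectrum. We will show that its {\it integral} governs the distribution of the whole spectrum, beyond the leading order.

\begin{definition}
The {\it capacitary volume of the boundary layer} of thickness $r>0$ is
\[
\cV_\Omega(r)=\int_\Omega\gamma_\Omega(x,r)\,dx.
\]
\end{definition}
The integrand is upper semicontinuous and vanishes on $\Omega\setminus\Omega_r$. In particular,
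\begin{equation}
\label{VleL}
\cV_\Omega(r)\le|\Omega_r|.
\end{equation}

\subsection{Results of the paper}
The following two-sided estimate removes both defects.

\begin{main}
For every $N\ge2$ there exist $c_N,C_N>0$ with the following property. For every open set $\Omega\subseteq\R^N$ with finite measure and every $\Lambda>0$, we have
\[
c_N\,\Lambda^\frac N2\,\cV_\Omega\left(\frac1{\sqrt\Lambda}\right)\le\frac1\Lambda\int_0^\Lambda\cR_\Omega(\mu)\,d\mu\le\sup_{0<\mu\le\Lambda}|\cR_\Omega(\mu)|\le C_N\,\Lambda^\frac N2\,\cV_\Omega\left(\frac1{\sqrt\Lambda}\right).
\]
\end{main}

We record three consequences. The first one is the sharp order in Courant's estimate.

\begin{coro1}
If $\Omega\subseteq\R^N$ is an open bounded Lipschitz set, then
\[
\cN_\Omega(\Lambda)=\rho_N\,|\Omega|\,\Lambda^\frac N2+O\big(\Lambda^\frac{N-1}2\big),\qquad\text{as }\Lambda\to+\infty.
\]
If $\Omega$ is bounded and convex, or if $N=2$ and $\Omega$ is the interior of a rectifiable Jordan curve, then
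\[
|\cR_\Omega(\Lambda)|\le C_N\,\mathcal H^{N-1}(\partial\Omega)\,\Lambda^\frac{N-1}2,\qquad\text{for every }\Lambda>0.
\]
\end{coro1}
The first statement holds for the Neumann-Laplacian as well, see Theorem \ref{teo:neumann}. The second consequence identifies the dimension in the Weyl--Berry problem.

\begin{coro2}
Let $\Omega\subseteq\R^N$ be an open set with finite measure and let $N-1\le d\le N$. Then
\[
\cR_\Omega(\Lambda)=O\big(\Lambda^\frac d2\big)\ \text{ as }\Lambda\to+\infty\qquad\Longleftrightarrow\qquad\cV_\Omega(r)=O\big(r^{N-d}\big)\ \text{ as }r\to0.
\]
The same is true with $o$ in place of $O$.
\end{coro2}

P\'olya conjectured that $\cR_\Omega\ge0$, and proved it for tiling sets in \cite{Pol}. Equivalently, every eigenvalue should satisfy
\begin{equation}
\label{polya}
\lambda_k(\Omega)\ge\left(\frac{k}{\rho_N\,|\Omega|}\right)^\frac2N.
\end{equation}
The Berezin--Li--Yau inequality \cite{Ber,LY} states that the mean value of $\cR_\Omega$ is nonnegative.

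\begin{coro3}
There exist $c_N>0$ and $n_N\in\mathbb N$ such that, for every open set $\Omega\subseteq\R^N$ with finite measure and every $n\ge n_N$, inequality \eqref{polya} holds for at least $c_N\,n$ indices $k\le n$. Moreover,
\begin{equation}
\label{bly}
\sum_k\big(\Lambda-\lambda_k(\Omega)\big)_+\le\frac{2\,\rho_N}{N+2}\,|\Omega|\,\Lambda^{1+\frac N2}\left(1-\frac{c_N}{1+|\Omega|^\frac1N\sqrt\Lambda}\right),\qquad\text{for every }\Lambda>0.
\end{equation}
\end{coro3}

\begin{remark}
Gan, Jiang and Lin \cite{GJL} showed that \eqref{polya} holds for infinitely many $k$, for bounded sets in dimension $N\ge3$. Improvements of the Berezin--Li--Yau inequality go back to Melas \cite{Mel}. One depending only on $|\Omega|^{1/N}\sqrt\Lambda$, with an exponentially small gain, is due to Frank, Larson and Pfeiffer \cite{FLP}. The gain in \eqref{bly} has the optimal order, as cubes show.
\end{remark}

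\subsection{Some comments on the main result}
The Main Theorem gives the order of the remainder, and not an asymptotic second term. The lower bound is for the mean value: a pointwise one would contain P\'olya's conjecture, which we do not prove. The constants are computable, but we do not track them.

Here are the ideas of the proofs, for $\Lambda=1$. We write $\cV=\cV_\Omega(1)$.
\begin{itemize}
\item {\it Lower bound}: we start from the identity behind the Berezin--Li--Yau inequality, whose error terms were also exploited in \cite{FLP}. If these are small, the projection of a plane wave on the low eigenfunctions provides a function of $W^{1,2}_0(\Omega)$ which is close to $1$ and has small gradient. This forces $\cV$ to be small.
\vskip.2cm
\item {\it Upper bound}: this is the main point. We first replace the Dirichlet condition by a potential barrier. We then switch the barrier on along a path of {\it complex absorbing} potentials, and follow the phase of a regularized determinant. When the absorption has strength $s\le1$, we blur the boundary at scale $1/s$. The derivative of the phase is then an integral over a region of volume $\cV/s$, and a crude bound would give $\cV\int ds/s$, i.e. a logarithm again. However, a slowly varying absorbing medium hardly reflects waves back to their source. This gains a factor $\sqrt s$ and makes the integral converge (Proposition \ref{prop:key}). The energy is never smoothed out, and no knowledge of the billiard flow is needed.
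\end{itemize}
The ingredients of the upper bound are classical. We use the Rellich--Morawetz multipliers and the Agmon--H\"ormander norm \cite{AH} in the manner of Perthame and Vega \cite{PV}, a radiation estimate in the spirit of Ikebe and Sait\=o \cite{IS}, Krein's spectral shift function, and an average over a coupling constant. What we believe to be new is the absorbing deformation which ties them to the eigenvalue count.

\subsection{Plan of the paper}
Section \ref{sec:2} gives a variational description of $\cV_\Omega$. Section \ref{sec:3} contains the estimates for the Helmholtz equation with absorption, and Section \ref{sec:4} turns them into a sharp Weyl law for potential wells. The lower and the upper bound of the Main Theorem are proved in Sections \ref{sec:5} and \ref{sec:6}. Section \ref{sec:7} deals with the corollaries and with Neumann conditions. Appendix \ref{sec:A} shows that capacity cannot be replaced by distance or by measure.

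\section{Preliminaries}
\label{sec:2}

\subsection{Notation}
We write $B_r$ for $B_r(0)$, and $\widehat f(\xi)=\int f(x)\,e^{-i\xi\cdot x}dx$. Integrals with no specified domain are over $\R^N$, and functions in $W^{1,2}_0(\Omega)$ are extended by zero. The letters $c,C$ denote positive constants depending only on $N$ and, in Sections \ref{sec:3} and \ref{sec:4}, on the parameters $T$ and $C_0$ appearing there.

For a compact subset $\Sigma$ of an open set $E$,
\[
\capa(\Sigma;E)=\inf\left\{\int_E|\nabla\psi|^2dx\,:\,\psi\in C^\infty_0(E),\ \psi\ge1\text{ on }\Sigma\right\}.
\]
The infimum is the same over compactly supported Lipschitz functions with $0\le\psi\le1$ and $\psi=1$ near $\Sigma$, see \cite[Chapter 2]{Maz}. We have the scaling relations
\begin{equation}
\label{scaling}
\cR_{t\Omega}(\Lambda/t^2)=\cR_\Omega(\Lambda),\qquad\cV_{t\Omega}(t\,r)=t^N\,\cV_\Omega(r).
\end{equation}

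\subsection{Translations}
For a measurable $U:\R^N\to[0,1]$ with $1-U\in L^1(\R^N)$, we set
\[
m_U(z)=\int U(x+z)\,\big(1-U(x)\big)\,dx,\qquad M(U)=\sup_{|z|\le1}m_U(z).
\]
The quantity $M(U)$ measures the region where $U$ passes from $0$ to $1$.

\begin{lemma}
\label{lm:trans}
The function $m_U$ is subadditive, and
\begin{equation}
\label{mU}
m_U(z)\le(1+|z|)\,M(U),\qquad m_U(z)=m_U(0)+\frac12\,\|U(\cdot+z)-U\|_{L^2}^2.
\end{equation}
\end{lemma}
\begin{proof}
Subadditivity follows from $a\,(1-c)\le a\,(1-b)+b\,(1-c)$, valid for $a,b,c\in[0,1]$. It implies the first formula, by cutting $z$ into at most $1+|z|$ steps of length at most $1$. The second one is obtained by expanding the square in terms of $1-U\in L^1\cap L^2$.
\end{proof}

\subsection{A variational description of the layer}
For an open set $\Omega$ with finite measure, we define
\[
\cM_\Omega(r)=\min_{\varphi\in W^{1,2}_0(\Omega)}\int_\Omega\Big[r^2\,|\nabla\varphi|^2+(1-\varphi)^2\Big]dx.
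\]
It scales like $\cV_\Omega$, and clearly
\begin{equation}
\label{doubling}
\cM_\Omega(t\,r)\le t^2\,\cM_\Omega(r),\qquad\text{for }t\ge1.
\end{equation}
We write $\cM_\Omega=\cM_\Omega(1)$ and call $\phi_\Omega$ the corresponding minimizer. It satisfies $0\le\phi_\Omega\le1$ and $-\Delta\phi_\Omega=1-\phi_\Omega$ weakly in $\Omega$. By testing this equation with $\phi_\Omega$, we get
\begin{equation}
\label{phi}
\int|\nabla\phi_\Omega|^2dx=\int\phi_\Omega\,(1-\phi_\Omega)\,dx,\qquad\cM_\Omega=\int_\Omega(1-\phi_\Omega)\,dx.
\end{equation}

\begin{lemma}
\label{lm:M}
We have
\[
M(1-\phi_\Omega)\le\frac32\,\cM_\Omega,\qquad M(1-1_\Omega)\le3\,\cM_\Omega,\qquad\cM_\Omega\ge\frac{c\,|\Omega|}{1+|\Omega|^{1/N}}.
\]
\end{lemma}
\begin{proof}
The first two estimates follow from \eqref{mU} and \eqref{phi}, since
\[
\|\phi_\Omega(\cdot+z)-\phi_\Omega\|_{L^2}\le|z|\,\|\nabla\phi_\Omega\|_{L^2}\qquad\text{and}\qquad\|1_\Omega-\phi_\Omega\|_{L^2}^2+\|\nabla\phi_\Omega\|_{L^2}^2=\cM_\Omega.
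\]
For $U=1-1_\Omega$ we have $m_U(z)=|\Omega|-|\Omega\cap(\Omega-z)|$, and the last term has integral $|\Omega|^2$. Thus the ball $B_R$ with volume $2\,|\Omega|$ contains a point $z$ with $m_U(z)\ge|\Omega|/2$. By \eqref{mU}, we get $|\Omega|/2\le3\,(1+R)\,\cM_\Omega$.
\end{proof}

\begin{proposition}
\label{prop:equiv}
For every $r>0$ we have $c\,\cV_\Omega(r)\le\cM_\Omega(r)\le C\,\cV_\Omega(r)$.
\end{proposition}
\begin{proof}
By scaling we take $r=1$, and write $\gamma(x)=\gamma_\Omega(x,1)$.

Let $\varphi\in C^\infty_0(\Omega)$ and let $\overline\varphi(x)$ be its mean on $B_2(x)$. Take a standard cut-off $\chi\in C^\infty_0(B_2(x))$, equal to $1$ on $\overline{B_1(x)}$. If $\overline\varphi(x)\ne0$, the function $\chi\,(1-\varphi/\overline\varphi(x))$ is admissible for the capacity of $\overline{B_1(x)}\setminus\Omega$. Poincar\'e's inequality then gives the Maz'ya-type estimate
\[
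\gamma(x)\,\overline\varphi(x)^2\le C\int_{B_2(x)}|\nabla\varphi|^2dy.
\]
We have $\gamma\le2\,(1-\overline\varphi)^2+2\,\gamma\,\overline\varphi^2$ and $\|\varphi-\overline\varphi\|_{L^2}\le2\,\|\nabla\varphi\|_{L^2}$. By integrating over $\Omega$ and minimizing over $\varphi$, we get the first inequality.

For the second one, we tile $\R^N$ by closed cubes $Q$ of diameter $1/10$, and call $Q^*$ the concentric cube three times as large. Let $\{\chi_Q\}$ be a smooth nonnegative partition of unity, with $\chi_Q$ supported in $Q^*$ and $|\nabla\chi_Q|\le C$. We say that $Q$ is {\it full} if $|Q\cap\Omega|\ge|Q|/2$. There are finitely many full cubes, and each of them contains a point $x$ with $\gamma(x)\le C\int_{Q\cap\Omega}\gamma\,dy$. Since $Q^*\subseteq\overline{B_1(x)}$, for every $\delta>0$ there is a Lipschitz function $\psi_Q$, equal to $1$ near $Q^*\setminus\Omega$, such that
\[
\|\psi_Q\|^2_{W^{1,2}}\le C\int_{Q\cap\Omega}\gamma\,dy+\delta.
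\]
We set $\chi=\sum\chi_Q$ and $\psi=\sum\chi_Q\,\psi_Q$, with both sums over the full cubes. Then $\chi-\psi\in W^{1,2}_0(\Omega)$ and, for $\delta$ small, $\|\psi\|^2_{W^{1,2}}\le C\,\cV_\Omega(1)+o(1)$.

If $\chi$ is not identically $1$ near $x$, then $x\in Q^*$ for a cube $Q$ which is not full. In this case $|B_1(x)\setminus\Omega|\ge|Q|/2$, and thus $\gamma(x)\ge c$ by Poincar\'e's inequality. Hence $|\nabla\chi|^2+(1-\chi)^2\le C\,\gamma$ everywhere. We conclude by testing $\cM_\Omega$ with $\chi-\psi$ and letting $\delta$ go to $0$.
\end{proof}

\section{Analysis of a Helmholtz equation with absorption}
\label{sec:3}

We say that $V\in L^\infty(\R^N;\C)$ is {\it absorbing} if $\beta:=-\Im V$ has positive essential infimum. In this case the operator
\[
L_V=-\Delta+V-1,\qquad\text{with domain }W^{2,2}(\R^N),
\]
is invertible and $\|L_V^{-1}\|\le1/\inf\beta$. Let $p_t$ be the heat kernel of $\R^N$. By the Dyson series, $e^{-tL_V}$ has a continuous kernel for $t>0$, and
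\begin{equation}
\label{heat}
|e^{-tL_V}(x,y)|\le e^{t\,(1+\|V\|_{L^\infty})}\,p_t(x-y).
\end{equation}
We split the resolvent into a short-range part and a smooth part:
\[
L_V^{-1}=S_V+G_V,\qquad S_V=\int_0^1e^{-tL_V}dt,\qquad G_V=L_V^{-1}\,e^{-L_V}.
\]
The operator $G_V$ has a continuous kernel $G_V(x,y)$. For a constant potential $v$ with $\Im v<0$, the kernel is a function $G_v(x-y)$, and we set
\[
g(v)=G_v(0)=\frac1{(2\pi)^N}\int\frac{e^{-(|\xi|^2+v-1)}}{|\xi|^2+v-1}\,d\xi.
\]

\subsection{Two a priori estimates}
Let $\|V\|_{L^\infty}\le T$. By \eqref{heat}, the function $u=G_V(\cdot,0)\in W^{2,2}(\R^N)$ solves
\begin{equation}
\label{helm}
-\Delta u-u=h:=f-V\,u,\qquad\text{with }|f(x)|\le C\,e^{-|x|^2/4}.
\end{equation}
We write $r=|x|$. For a parameter $R\ge1$, we use the weights
\[
\varrho=\sqrt{R^2+r^2},\qquad a=|\nabla\varrho|=\frac r\varrho,\qquad b=\partial_ra=\frac{R^2}{\varrho^3}.
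\]
They satisfy
\[
D^2\varrho\ge b\,\mathrm{Id},\quad0\le\Delta\varrho\le\frac NR,\quad|\Delta^2\varrho|\le\frac C{\varrho^3},\quad|\nabla b|\le\frac{3R^2}{\varrho^4},\quad b\le\frac1R,\quad b\ge\frac cR\ \text{ on }B_R.
\]
Multiplying \eqref{helm} by $2\,\nabla\varrho\cdot\nabla\overline u+\Delta\varrho\,\overline u$ and taking the real part, we get the Rellich--Morawetz inequality
\begin{equation}
\label{rellich}
2\int b\,|\nabla u|^2dx\le\frac12\int\Delta^2\varrho\,|u|^2dx+\Re\int h\,\big(2\,a\,\partial_r\overline u+\Delta\varrho\,\overline u\big)\,dx.
\end{equation}
Multiplying by $w\,\overline u$, with $w$ real, bounded and Lipschitz, we get
\begin{equation}
\label{mult}
\int w\,\big(|\nabla u|^2-|u|^2\big)\,dx+\int\overline u\,\nabla w\cdot\nabla u\,dx=\int w\,h\,\overline u\,dx.
\end{equation}

The point of the next lemma is that $\inf\beta$ does not enter the constants.

\begin{lemma}
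\label{lm:lap}
Let $V$ be absorbing, with $\|V\|_{L^\infty}\le T$. Suppose that for some $K\ge1$
\begin{equation}
\label{H}
\int_{B_1(x)}|V|\,dz\le K\,\beta(y),\qquad\text{for every $x$ and a.\,e. }y\in B_2(x).
\end{equation}
Then $u=G_V(\cdot,0)$ satisfies
\begin{equation}
\label{AH}
\sup_{R\ge1}\frac1R\int_{B_R}\big(|u|^2+|\nabla u|^2\big)\,dx+\int|V|\,\big(|u|^2+|\nabla u|^2\big)\,dx\le C\,K^2.
\end{equation}
Moreover, $|G_V(x,y)|\le C\,K\,(1+|x-y|)$ for every $x,y$.
\end{lemma}
\begin{proof}
We set $e=|u|^2+|\nabla u|^2$ and
\[
\mathsf n(R)^2=\sup_{R'\ge R}\frac1{R'}\int_{B_{R'}}e\,dx<+\infty,\qquad\mathsf n=\mathsf n(1).
\]
A dyadic decomposition gives
\begin{equation}
\label{dyadic}
\int\frac e{\varrho^{k}}\,dx\le\frac{C\,\mathsf n(R)^2}{R^{k-1}}\quad\text{for }k=3,4,\qquad\int(1+r)\,|f|\,\sqrt e\,dx\le C\,\mathsf n.
\end{equation}
The imaginary part of \eqref{mult} with $w=1$ yields $\int\beta\,|u|^2dx\le C\,\mathsf n$. By interior elliptic estimates,
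\begin{equation}
\label{local}
\sup_{B_1(x)}e\le C\int_{B_2(x)}|u|^2dy+C\sup_{B_2(x)}|f|^2.
\end{equation}
We multiply by $\int_{B_1(x)}|V|\,dz$, integrate in $x$ and use \eqref{H}. This gives
\begin{equation}
\label{Ve}
\int|V|\,e\,dx\le C\,K\int\beta\,|u|^2dx+C\le C\,(K\,\mathsf n+1).
\end{equation}
In particular, $\int|h|\,\sqrt e\,dx\le C\,(K\,\mathsf n+1)$. We now combine \eqref{rellich} with the real part of \eqref{mult} for $w=b$. By \eqref{dyadic}, we obtain
\[
\frac1R\int_{B_R}e\,dx\le C\int b\,e\,dx\le\frac CR\,\mathsf n(R)^2+C\,(K\,\mathsf n+1).
\]
We take the supremum over $R\ge R_0$, with $R_0$ a large constant, and absorb the first term. Since $\mathsf n^2\le R_0\,\mathsf n(R_0)^2$, we get $\mathsf n^2\le C\,(K\,\mathsf n+1)$, that is $\mathsf n\le C\,K$. With \eqref{Ve}, this proves \eqref{AH}. The pointwise bound follows from \eqref{local} and from the translation invariance of the assumptions.
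\end{proof}

When the absorption varies slowly, $u$ is almost outgoing.

\begin{lemma}
\label{lm:out}
Let $V=-i\,\beta$ be absorbing, with $\beta\le2$ and $|\nabla\beta|\le C_0\,s\,\beta$ for some $0<s\le1$. Then \eqref{H} holds with $K=C$, and $u=G_V(\cdot,0)$ satisfies
\[
\int_{B_R}|\partial_ru-i\,u|^2dx\le C\,(1+s\,R),\qquad\text{for every }R\ge1.
\]
\end{lemma}
\begin{proof}
Condition \eqref{H} holds because $\log\beta$ is $C_0$-Lipschitz. Thus \eqref{AH} and \eqref{dyadic} are available, with constants in place of $K$ and $\mathsf n$. Here $h=f+i\,\beta\,u$. Since $a\le r/R$, $b\le1/R$ and $\Delta\varrho\le N/R$, all the terms containing $f$ below are $O(1/R)$.

By \eqref{rellich},
\[
2\int b\,|\nabla u|^2dx\le2\int a\,\beta\,\Im(\overline u\,\partial_ru)\,dx+\frac CR\le\int a\,\beta\,\big(|u|^2+|\nabla u|^2\big)\,dx+\frac CR.
\]
We take the real part of \eqref{mult} with $w=a\,\beta$. As $|\nabla w|\le(1/R+C_0\,s)\,\beta$, the second bound in \eqref{AH} allows us to replace $|\nabla u|^2$ by $|u|^2$ in the last integral, with an error $C\,(1/R+s)$. Therefore
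\[
\int b\,|\nabla u|^2dx\le\int a\,\beta\,|u|^2dx+C\left(\frac1R+s\right).
\]
The real part of \eqref{mult} with $w=b$ and its imaginary part with $w=a$ give, respectively,
\[
\int b\,|u|^2dx=\int b\,|\nabla u|^2dx+O\left(\frac1R\right),\qquad\int b\,\Im(\overline u\,\partial_ru)\,dx=\int a\,\beta\,|u|^2dx+O\left(\frac1R\right).
\]
Since $|\partial_ru-i\,u|^2\le|\nabla u|^2+|u|^2-2\,\Im(\overline u\,\partial_ru)$, the last three relations imply
\[
\int b\,|\partial_ru-i\,u|^2dx\le C\left(\frac1R+s\right).
\]
We conclude by recalling that $b\ge c/R$ on $B_R$.
\end{proof}

\subsection{The kernel on the diagonal}
We set $k(z)=(1+|z|)\int_0^1p_t(z)\,dt$. This function is integrable and all its moments are finite.

\begin{lemma}
\label{lm:diag}
Let $V=v+q$, with $v$ constant. Suppose that $V$ and $v$ are absorbing and bounded by $T$, and that $|G_V(x,y)|$ and $|G_v(x-y)|$ do not exceed $K\,(1+|x-y|)$, for some $K\ge1$. Then
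\[
\left|G_V(y,y)-g(v)+\int G_v(y-x)\,q(x)\,G_V(x,y)\,dx\right|\le C\,K\int k(x-y)\,|q(x)|\,dx.
\]
\end{lemma}
\begin{proof}
The resolvent identity and Duhamel's formula read
\[
L_V^{-1}-L_v^{-1}=-(S_v+G_v)\,q\,(S_V+G_V),\qquad S_V-S_v=-\iint_{\{t+t'\le1\}}e^{-tL_v}\,q\,e^{-t'L_V}dt\,dt',
\]
where $t,t'\in[0,1]$. By subtracting, we get
\[
G_V-G_v+G_v\,q\,G_V=-S_v\,q\,G_V-G_v\,q\,S_V-\iint_{\{t+t'>1\}}e^{-tL_v}\,q\,e^{-t'L_V}dt\,dt'.
\]
All these operators have continuous kernels, which we evaluate at $(y,y)$. The first two terms on the right-hand side are estimated by \eqref{heat} and by the assumption. In the third one, either $t$ or $t'$ exceeds $1/2$, so that one of the two heat kernels is bounded by a constant. Integrating the other one in time gives the claimed bound.
\end{proof}

The following estimate is the reason why no logarithm appears.

\begin{proposition}
\label{prop:key}
Let $0<\eps,s\le1$ and let $\sigma:\R^N\to(0,1)$. Set $\tau=1-\sigma$ and suppose that
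\begin{equation}
\label{slow}
|\nabla\sigma|\le C_0\,s\,\min\{\sigma,\tau\},\qquad\tau(x)\le C_0\,(1+s\,|x-y|)^{N+2}\,\tau(y),\quad\text{for every }x,y.
\end{equation}
Then for $V=-i\,\eps-i\,s\,\sigma$ and $v=-i\,(\eps+s)$ we have
\[
|G_V(y,y)-g(v)|\le C\,\sqrt s\,\tau(y),\qquad\text{for every }y\in\R^N.
\]
\end{proposition}
\begin{proof}
We can take $y=0$. Lemmas \ref{lm:lap} and \ref{lm:out} apply to both $V$ and $v$, with $K=C$. We use Lemma \ref{lm:diag} with $q=i\,s\,\tau$. By \eqref{slow}, its right-hand side is at most $C\,s\,\tau(0)$. Thus it is sufficient to prove that
\begin{equation}
\label{return}
\left|\int w\,\Gamma\,u\,dx\right|\le\frac C{\sqrt s},\qquad\text{where }u=G_V(\cdot,0),\quad\Gamma=G_v,\quad w=\frac\tau{\tau(0)}.
\end{equation}
There is no complex conjugation here: $\Gamma$ and $u$ are both outgoing, so their product oscillates.

Let $\kappa=\sqrt{1+i\,(\eps+s)}$, so that $\Im\kappa\ge(\eps+s)/3$ and $|\kappa-1|\le\eps+s$. The kernel of $L_v^{-1}$ is
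\[
\frac i4\left(\frac\kappa{2\pi r}\right)^{\frac N2-1}H^{(1)}_{\frac N2-1}(\kappa\,r).
\]
By the standard asymptotics of Hankel functions, for $r\ge1$ this kernel is $O(r^{-(N-1)/2}\,e^{-r\Im\kappa})$, and applying $\partial_r-i\,\kappa$ to it gains a factor $1/r$. The kernel of $S_v$ and its gradient have Gaussian decay. Since $|\kappa-1|\,e^{-r\Im\kappa}\le C\,r^{-1}e^{-sr/4}$, we get
\begin{equation}
\label{hankel}
|\Gamma|+r\,|\partial_r\Gamma-i\,\Gamma|\le C\,r^{-\frac{N-1}2}\,e^{-\frac{s\,r}4},\qquad\text{for }r\ge1.
\end{equation}
Let $\chi$ be a fixed smooth function, equal to $0$ on $B_1$ and to $1$ outside $B_2$. By Lemma \ref{lm:lap}, the integral of $(1-\chi)\,w\,\Gamma\,u$ is bounded by $C$. For the remaining part we use
\[
\begin{split}
\mathrm{div}\left(\chi\,w\,\Gamma\,u\,\frac xr\right)&=2\,i\,\chi\,w\,\Gamma\,u+\chi\,w\,\Big[\Gamma\,(\partial_ru-i\,u)+u\,(\partial_r\Gamma-i\,\Gamma)\Big]\\
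&\quad+\Gamma\,u\left(\partial_r(\chi\,w)+\frac{N-1}r\,\chi\,w\right).
\end{split}
\]
The left-hand side has zero integral. By \eqref{slow} we have $w+|\nabla w|/s\le C\,e^{sr/8}$, and thus \eqref{hankel} gives
\[
\left|\int\chi\,w\,\Gamma\,u\,dx\right|\le C\int_{\{r>1\}}r^{-\frac{N-1}2}\,e^{-\frac{s\,r}8}\left[|\partial_ru-i\,u|+\left(s+\frac1r\right)|u|\right]dx.
\]
By the Cauchy--Schwarz inequality, \eqref{AH} and Lemma \ref{lm:out}, the shell $\{R<r<2R\}$ contributes at most $C\,\sqrt R\,(1+s\,R)\,e^{-sR/8}$. Summing over $R=1,2,4,\dots$ proves \eqref{return}.
\end{proof}

\section{A Weyl law for potential wells}
\label{sec:4}

\subsection{A phase function}
Let $\cP$ be the Banach space of the complex potentials
\[
V=v+q,\qquad\text{with }v\in\C\ \text{ and }\ \|V\|_\cP:=|v|+\big\|(1+|x|)^{N+\frac12}\,q\big\|_{L^\infty}<+\infty.
\]
The absorbing ones form an open convex subset $\cP_-$. If $V\in\cP$ is real and $v>1$, the spectrum of $-\Delta+V$ below $v$ is discrete. We then call $n(V)$ the number of eigenvalues smaller than $1$. We write $\overline n(V)$ for $n(V)$ plus half of the multiplicity of $1$ as an eigenvalue.

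We need three standard facts, where $\|\cdot\|_1$ denotes the trace norm.
\begin{enumerate}
\item[(T1)] We have $\|q\,e^{t\Delta}\|_1\le C\,(1+t^{-N/2})\,\|q\|_\cP$. This is a case of the Birman--Solomyak estimate, see \cite[Theorem 4.5]{Sim}.
\item[(T2)] If a trace class operator $A$ has a continuous kernel and $w$ is bounded, then $\Tr(w\,A)=\int w(y)\,A(y,y)\,dy$, see \cite{Bri}.
\item[(T3)] (Krein, see \cite[Chapter 8]{Yaf}.) Let $A_0,A_1$ be bounded nonnegative operators, with $A_1-A_0$ of trace class. There is a real function $\zeta$, supported in $[0,+\infty)$, such that $\|\zeta\|_{L^1}\le\|A_1-A_0\|_1$ and $\Tr(f(A_1)-f(A_0))=\int f'\,\zeta\,dx$ for $f\in C^2(\R)$. For a.\,e. $x>\|A_0\|$, the value $\zeta(x)$ is the number of eigenvalues of $A_1$ larger than $x$.
\end{enumerate}

\begin{lemma}
\label{lm:phase}
There exist holomorphic functions $\Phi:\cP_-\to\C$ and $\Psi:\{\Im v<0\}\to\C$ with the following properties.
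\begin{enumerate}
\item[(a)] $\Phi$ vanishes on constant potentials and $\Psi'=g$. Along every $C^1$ path $V=v+q$ in $\cP_-$,
\begin{equation}
\label{dPhi}
\dot\Phi=\int\dot V(y)\,\big(G_V(y,y)-g(v)\big)\,dy+g(v)\int\dot q\,dy,
\end{equation}
where the dot is the derivative along the path.
\item[(b)] If $V\in\cP$ is real and $v\ge3$, then as $\eps\searrow0$
\[
\Im\Phi(V-i\,\eps)\to-\pi\,\overline n(V),\qquad\Im\Psi(v-i\,\eps)\to0,\qquad\Im\Psi(-i\,\eps)\to-\pi\,\rho_N.
\]
These quantities are bounded, uniformly for $0<\eps\le1$ and for such $V$ in a bounded subset of $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it (a)} In the $n$-th term of the Dyson series for $e^{t(\Delta-q)}-e^{t\Delta}$, one of the heat operators has time at least $t/(n+1)$. By (T1), the series converges in trace norm. Hence
\[
D_t(V):=e^{-tL_V}-e^{-tL_v}
\]
is an entire function of $V\in\cP$ with values in the trace class, bounded on bounded sets. Termwise differentiation and cyclicity of the trace give
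\begin{equation}
\label{dD}
\big(\Tr D_t\big)^{\displaystyle\cdot}=-t\,\dot v\,\Tr D_t-t\,\Tr\big(\dot q\,e^{-tL_V}\big).
\end{equation}
The identity
\[
G_V-G_v=D_1(V)\,L_V^{-1}-L_v^{-1}\,\big(e^{-L_v}q\big)\,L_V^{-1}
\]
shows that $\Theta(V):=\Tr(G_V-G_v)$ is holomorphic on $\cP_-$. It also shows that $\Theta(V+\mu)=O(e^{-\mu})$ for $\mu\ge0$, locally uniformly in $V$. We can thus define the holomorphic function
\[
\Phi(V)=-\int_0^{+\infty}\Theta(V+\mu)\,d\mu.
\]
Suppose first that $\inf\Re V>2$. Then $G_V=\int_1^\infty e^{-tL_V}dt$, and $\|D_t\|_1=O(t\,e^{-t})$ by the semigroup property. Therefore
\begin{equation}
\label{Phiheat}
\Phi(V)=-\int_1^{+\infty}\Tr D_t(V)\,\frac{dt}t,
\end{equation}
and \eqref{dD} gives $\dot\Phi=\dot v\,\Theta(V)+\Tr(\dot q\,G_V)$. Both sides are holomorphic in $V$, so this identity holds on the whole $\cP_-$. It is the same as \eqref{dPhi}, by (T2) and since $\Tr(\dot q\,G_v)=g(v)\int\dot q\,dy$.

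For a real function $\xi$ which vanishes near $-\infty$ and such that $\xi\,e^{-E/2}\in L^1(\R)$, we set
\[
J_\xi(z)=-\int_\R\xi(E)\,\frac{e^{-(E+z-1)}}{E+z-1}\,dE,\qquad\text{for }\Im z<0.
\]
We take $\Psi=J_\nu$, with $\nu(E)=\rho_N\,E_+^{N/2}$. An integration by parts gives $\Psi'=g$.

\vskip.2cm\noindent
{\it (b)} We apply (T3) to $A_1=e^{(\Delta-V)/2}$ and $A_0=e^{(\Delta-v)/2}$, and set $\xi(E)=\zeta(e^{-E/2})$. Then
\[
\Tr D_t(V)=t\int_\R\xi(E)\,e^{-t(E-1)}\,dE\quad\text{for }t\ge1,\qquad\int_\R|\xi|\,e^{-\frac E2}\,dE\le2\,\|A_1-A_0\|_1.
\]
For $E<v$, the value $\xi(E)$ counts the eigenvalues of $-\Delta+V$ below $E$. In particular, $\xi$ is nondecreasing on $(-\infty,3)$, so the last integral also controls $\xi$ on $(-\infty,2]$. By \eqref{Phiheat}, we have $\Phi(V+z)=J_\xi(z)$ when $\Re z$ is large, and thus whenever $\Im z<0$. We now observe that
\[
\Im\frac{e^{i\eps}}{x-i\,\eps}=\cos\eps\,\frac\eps{x^2+\eps^2}+\frac{x\,\sin\eps}{x^2+\eps^2}.
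\]
The first term is a multiple of the Poisson kernel. The second one is bounded by $1/2$ and converges pointwise to $0$. Hence $\Im J_\xi(-i\,\eps)$ converges to $-\pi\,(\xi(1^-)+\xi(1^+))/2=-\pi\,\overline n(V)$, with the claimed uniform bound. The same argument, applied to $\nu(\cdot-v)$ and to $\nu$, gives the statements for $\Psi$.
\end{proof}

\subsection{Counting the eigenvalues}
The potentials in the next result vanish where $U=0$ and are equal to $4$ where $U=1$. No regularity is required.

\begin{theorem}
\label{teo:well}
Let $U:\R^N\to[0,1]$ be measurable and such that $1-U$ has compact support. Let $W$ be a real measurable function such that
\[
|W|\le T\,U\qquad\text{and}\qquad|W-4|\le T\,(1-U).
\]
Then
\[
\left|n(W)-\rho_N\int(1-U)\,dx\right|\le C_{N,T}\,M(U).
\]
\end{theorem}
\begin{proof}
We write $A=\int(1-U)\,dx$ and $M=M(U)$. If $A=0$, then $W=4$ and there is nothing to prove, so we assume $A>0$. We fix $0<\eps\le1$; no constant will depend on it. On $\cP_-$, we consider
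\[
F(V)=\Phi(V)+A\,\big(\Psi(v)-\Psi(-i\,\eps)\big).
\]
Then $F(-i\,\eps)=0$, and by \eqref{dPhi}
\begin{equation}
\label{dF}
\dot F=\int\dot V(y)\,\big(G_V(y,y)-g(v)\big)\,dy+g(v)\left(\int\dot q\,dy+A\,\dot v\right).
\end{equation}
Let $\eta$ be the probability density proportional to $(1+|x|^2)^{-(N+2)/2}$. It has finite first moment, and
\begin{equation}
\label{eta}
(1+|x|)\,|\nabla\eta(x)|\le C\,\eta(x),\qquad\eta(x+z)\le C\,(1+|z|)^{N+2}\,\eta(x).
\end{equation}
For $0<s\le1$, we set
\[
\eta_s(x)=s^N\,\eta(s\,x),\qquad\sigma_s=U*\eta_s,\qquad\tau_s=1-\sigma_s=(1-U)*\eta_s.
\]
We drop the subscript when $s=1$. Observe that $\int\tau_s\,dx=A$.

\vskip.2cm\noindent
{\bf 1. Switching on the absorption.} We follow the path
\[
V_s=-i\,\eps-i\,s\,\sigma_s,\qquad v_s=-i\,(\eps+s),\qquad q_s=i\,s\,\tau_s,\qquad0<s\le1.
\]
Since $1-U$ has compact support, we have $\tau_s\le C_U\,s^N(1+s\,|x|)^{-N-2}$, with $C_U$ depending on $U$. Thus $\|q_s\|_\cP=O(\sqrt s)$, and the path is $C^1$ in $\cP_-$ and converges to $-i\,\eps$ as $s$ goes to $0$.

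The last term in \eqref{dF} vanishes. By \eqref{eta}, we have $|\dot V_s|=|U*\partial_s(s\,\eta_s)|\le C\,\sigma_s$, and \eqref{slow} holds for $\sigma_s$ with $C_0=C_0(N)$. Proposition \ref{prop:key} and \eqref{mU} then give
\[
|\dot F|\le C\,\sqrt s\int\sigma_s\,\tau_s\,dy=C\,\sqrt s\int m_U\,(\eta_s*\eta_s)\,dz\le\frac{C\,M}{\sqrt s}.
\]
This is integrable on $(0,1)$, and therefore
\begin{equation}
\label{step1}
|F(-i\,\eps-i\,\sigma)|\le C\,M.
\end{equation}

\vskip.2cm\noindent
{\bf 2. Raising the barrier.} We now consider the potentials
\[
V=t\,W+z\,\sigma-i\,\eps,\qquad v=4\,t+z-i\,\eps,\qquad q=t\,(W-4)-z\,\tau,
\]
in the following two ranges:
\[
\big\{0\le t\le1,\ z=-i\big\}\qquad\text{and}\qquad\big\{t=1,\ |\Re z|\le1,\ -1\le\Im z<0\big\}.
\]
We set $\theta=-\Im z$, so that $\beta=\eps+\theta\,\sigma$. For $|x-y|\le2$ we have $\int_{B_1(x)}(U+\sigma)\,dx'\le C\,\sigma(y)$. Hence \eqref{H} holds with $K=C/\theta$.

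In both ranges, $v$ is bounded and $1-v$ has distance at least $1$ from $[0,+\infty)$. By shifting the contour in the Fourier integral, we get $|G_v(x)|\le C\,e^{-c|x|}$. Lemmas \ref{lm:lap} and \ref{lm:diag} then yield
\[
|G_V(y,y)-g(v)|\le\frac C\theta\int\widetilde k(x-y)\,\big(1-U(x)+\tau(x)\big)\,dx,
\]
where $\widetilde k(x)=k(x)+(1+|x|)\,e^{-c|x|}$. The derivatives of $V$ with respect to $t$ and $z$ are bounded by $C\,(U+\sigma)$. Thus the first term in \eqref{dF} is bounded by
\[
\frac C\theta\int m_U\,\big(\widetilde k+2\,\widetilde k*\eta+\widetilde k*\eta*\eta\big)\,dx\le\frac{C\,M}\theta,
\]
thanks to \eqref{mU}. The last term in \eqref{dF} vanishes for the derivative in $z$. For the derivative in $t$, it equals $g(v)\int(W-4\,U)\,dx$. This is at most $C\,M$ in absolute value, because
\[
|W-4\,U|=|(1-U)\,W+U\,(W-4)|\le2\,T\,U\,(1-U).
\]
Let $f(z)=F(W+z\,\sigma-i\,\eps)$, which is holomorphic for $\Im z<\eps$. Starting from \eqref{step1}, we integrate first in $t$ and then in $z$. We obtain
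\begin{equation}
\label{log}
|f(x-i\,\theta)|\le C\,M\left(1+\log\frac1\theta\right),\qquad\text{for }|x|\le1,\ 0<\theta\le1.
\end{equation}

\vskip.2cm\noindent
{\bf 3. Back to real potentials.} The right-hand side of \eqref{log} is integrable in $\theta$. By Cauchy's theorem on the two unit squares lying below $[-1,0]$ and $[0,1]$, we get
\[
\left|\int_{-1}^0f(x)\,dx\right|+\left|\int_0^1f(x)\,dx\right|\le C\,M.
\]
We take imaginary parts and let $\eps$ go to $0$. By Lemma \ref{lm:phase} (b) and dominated convergence,
\[
\left|\rho_N\,A-\int_{-1}^0\overline n(W+x\,\sigma)\,dx\right|+\left|\rho_N\,A-\int_0^1\overline n(W+x\,\sigma)\,dx\right|\le C\,M.
\]
Since $\sigma>0$, the min-max principle gives $\overline n(W+x\,\sigma)\le n(W)\le\overline n(W-x\,\sigma)$ for $0<x\le1$. The conclusion follows.
\end{proof}

\section{Proof of the Main Theorem: lower bound}
\label{sec:5}

We first show that a characteristic function cannot be concentrated on low frequencies, unless its translates are close to it.

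\begin{lemma}
\label{lm:indicator}
For every measurable set $\Omega$ with finite measure,
\[
\int\min\{|\xi|^2,1\}\,\big|\widehat{1_\Omega}\big|^2d\xi\le C\int_{\{|\xi|>3\}}\big|\widehat{1_\Omega}\big|^2d\xi.
\]
\end{lemma}
\begin{proof}
Let $U=1-1_\Omega$ and $I(t)=\int\min\{|\xi|^2/t^2,1\}\,|\widehat{1_\Omega}|^2d\xi$. By \eqref{mU},
\[
m_U(z)=\frac1{(2\pi)^N}\int\big(1-\cos(\xi\cdot z)\big)\,\big|\widehat{1_\Omega}\big|^2d\xi.
\]
Thus $I(t)$ is comparable to the mean of $m_U$ on $B_{1/t}$. Subadditivity gives $m_U(z)\le n\,m_U(z/n)$ for every integer $n\ge1$. Therefore
\[
I(1)\le C\,n\,I(n)\le\frac{9\,C}n\,I(1)+C\,n\int_{\{|\xi|>3\}}\big|\widehat{1_\Omega}\big|^2d\xi.
\]
It is now sufficient to choose $n\ge18\,C$.
\end{proof}

\begin{theorem}
\label{teo:lower}
For every open set $\Omega\subseteq\R^N$ with finite measure, we have
\[
D:=\int_0^1\cR_\Omega(\mu)\,d\mu\ge c\,\cM_\Omega.
\]
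\end{theorem}
\begin{proof}
Let $P$ be the orthogonal projection of $L^2(\Omega;\C)$ onto the span of the eigenfunctions with eigenvalue smaller than $1$, and let $e_\xi(x)=e^{i\xi\cdot x}\,1_\Omega(x)$. All the norms below are in $L^2$. By Plancherel's theorem,
\[
\int_0^1\cN_\Omega(\mu)\,d\mu=\sum_k\big(1-\lambda_k(\Omega)\big)_+=\frac1{(2\pi)^N}\int(1-|\xi|^2)\,\|Pe_\xi\|^2d\xi.
\]
Since $\|e_\xi\|^2=|\Omega|$, we get the identity
\begin{equation}
\label{berezin}
(2\pi)^N\,D=\int_{\{|\xi|<1\}}(1-|\xi|^2)\,\|e_\xi-Pe_\xi\|^2d\xi+\int_{\{|\xi|>1\}}(|\xi|^2-1)\,\|Pe_\xi\|^2d\xi.
\end{equation}
We consider $\varphi_\xi=e^{-i\xi\cdot x}\,Pe_\xi\in W^{1,2}_0(\Omega;\C)$. Then
\[
\|1_\Omega-\varphi_\xi\|=\|e_\xi-Pe_\xi\|,\qquad\widehat{\varphi_\xi}(\xi')=\langle e_\xi,Pe_{\xi+\xi'}\rangle.
\]
If $|\xi|<1/2$ and $|\xi'|>3$, the point $\xi''=\xi+\xi'$ satisfies $|\xi'|^2\le C\,(|\xi''|^2-1)$. Using Plancherel's theorem in the variable $\xi$, we obtain
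\[
\int_{\{|\xi|<1/2\}}\int_{\{|\xi'|>3\}}|\xi'|^2\,\big|\widehat{\varphi_\xi}(\xi')\big|^2d\xi'\,d\xi\le C\int_{\{|\xi''|>1\}}(|\xi''|^2-1)\,\|Pe_{\xi''}\|^2d\xi''.
\]
By \eqref{berezin}, there is a point of $B_{1/2}$ such that the corresponding function, which we call $\varphi$, satisfies
\[
\|1_\Omega-\varphi\|^2+\int_{\{|\xi|>3\}}|\xi|^2\,|\widehat\varphi|^2d\xi\le C\,D.
\]
This implies $\int_{\{|\xi|>3\}}|\widehat{1_\Omega}|^2d\xi\le C\,D$. By Lemma \ref{lm:indicator}, we also get
\[
\int_{\{|\xi|\le3\}}|\xi|^2\,|\widehat\varphi|^2d\xi\le18\int\min\{|\xi|^2,1\}\,\big|\widehat{1_\Omega}\big|^2d\xi+C\,\|1_\Omega-\varphi\|^2\le C\,D.
\]
Hence $\|\nabla\varphi\|^2+\|1_\Omega-\varphi\|^2\le C\,D$, and we conclude by testing $\cM_\Omega$ with $\Re\varphi$.
\end{proof}
By \eqref{scaling} and Proposition \ref{prop:equiv}, this is the lower bound of the Main Theorem.

\section{Proof of the Main Theorem: upper bound}
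\label{sec:6}

\begin{theorem}
\label{teo:upper}
For every open set $\Omega\subseteq\R^N$ with finite measure, we have
\[
\big|\cN_\Omega(1)-\rho_N\,|\Omega|\big|\le C\,\cM_\Omega.
\]
\end{theorem}
\begin{proof}
We first suppose that $\Omega$ is bounded. We apply Theorem \ref{teo:well} twice, with $W=4\,U$ and $T=4$.

Take $U=1-1_\Omega$. The potential vanishes on $\Omega$, so the min-max principle and Lemma \ref{lm:M} give
\[
\cN_\Omega(1)\le n(4\,U)\le\rho_N\,|\Omega|+C\,\cM_\Omega.
\]

Now take $U=1-\phi$, where $\phi=\phi_\Omega$. Let $w\ne0$ be in the real span of the eigenfunctions of $-\Delta+4\,U$ with eigenvalue smaller than $1$. By elliptic regularity $w\in W^{1,\infty}(\R^N)$, and thus $\phi\,w$ and $\phi\,w^2$ belong to $W^{1,2}_0(\Omega)$. The equation for $\phi$ yields
\[
\int|\nabla(\phi\,w)|^2dx=\int\phi^2\,|\nabla w|^2dx+\int\nabla\phi\cdot\nabla(\phi\,w^2)\,dx\le\int|\nabla w|^2dx+\int\phi\,(1-\phi)\,w^2dx.
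\]
Since $\phi\,(1-\phi)+1-\phi^2\le3\,U$, we get
\[
\int\Big[|\nabla(\phi\,w)|^2-(\phi\,w)^2\Big]dx\le\int\Big[|\nabla w|^2+(3\,U-1)\,w^2\Big]dx<0.
\]
In particular, the map $w\mapsto\phi\,w$ is injective on this span, and $\cN_\Omega(1)\ge n(4\,U)$. By Theorem \ref{teo:well}, Lemma \ref{lm:M} and \eqref{phi}, we obtain
\[
\cN_\Omega(1)\ge\rho_N\int\phi\,dx-C\,\cM_\Omega=\rho_N\,|\Omega|-(\rho_N+C)\,\cM_\Omega.
\]

If $\Omega$ is unbounded, we use the sets $\Omega\cap B_j$. By density of $C^\infty_0(\Omega)$ in $W^{1,2}_0(\Omega)$, we have $\cN_{\Omega\cap B_j}(1)=\cN_\Omega(1)$ for $j$ large, and $\limsup_j\cM_{\Omega\cap B_j}\le\cM_\Omega$. Thus the estimate passes to the limit.
\end{proof}

By scaling and \eqref{doubling}, for $0<\mu\le\Lambda$ we get
\[
|\cR_\Omega(\mu)|\le C\,\mu^\frac N2\,\cM_\Omega\left(\frac1{\sqrt\mu}\right)\le C\,\mu^{\frac N2-1}\,\Lambda\,\cM_\Omega\left(\frac1{\sqrt\Lambda}\right)\le C\,\Lambda^\frac N2\,\cM_\Omega\left(\frac1{\sqrt\Lambda}\right).
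\]
In view of Proposition \ref{prop:equiv}, the proof of the Main Theorem is complete.

\section{Consequences and extension to Neumann conditions}
\label{sec:7}

\begin{proof}[Proof of Corollary 1]
By \eqref{VleL}, it is sufficient to estimate $|\Omega_r|$. For a bounded Lipschitz set, $|\Omega_r|=O(r)$. For a convex set, the perimeters of the inner parallel sets do not exceed that of $\Omega$, so that $|\Omega_r|\le r\,\mathcal H^{N-1}(\partial\Omega)$. If $\Omega$ is bounded by a Jordan curve of length $\ell$, then $\Omega_r$ is covered by $1+\ell/r$ disks of radius $2\,r$, and $|\Omega|\le\ell^2$. Hence $|\Omega_r|\le8\,\pi\,r\,\ell$ for every $r>0$.
\end{proof}

\begin{proof}[Proof of Corollary 2]
The upper bound of the Main Theorem gives one implication. The other one follows from the lower bound, since a bound $O(\Lambda^{d/2})$ or $o(\Lambda^{d/2})$ on $\cR_\Omega$ is inherited by its mean value.
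\end{proof}

\begin{proof}[Proof of Corollary 3]
Let $Y=\Lambda^{N/2}\,\cV_\Omega(1/\sqrt\Lambda)$. By Proposition \ref{prop:equiv} and Lemma \ref{lm:M} applied to $\sqrt\Lambda\,\Omega$, we have
\begin{equation}
\label{iso}
Y\ge\frac{c\,|\Omega|\,\Lambda^\frac N2}{1+|\Omega|^\frac1N\sqrt\Lambda}.
\end{equation}
Together with the lower bound of the Main Theorem, this gives \eqref{bly}.

We now set $w(\mu)=\rho_N\,|\Omega|\,\mu^{N/2}$ and choose $\Lambda$ such that $w(\Lambda)=n$. On $(0,\Lambda)$, the function $\cR_\Omega$ is at most $C_N\,Y$ and has mean at least $c_N\,Y$. Thus the set
\[
S=\left\{\mu\in(0,\Lambda)\,:\,\cR_\Omega(\mu)\ge\frac{c_N}2\,Y\right\}
\]
has measure at least $\delta\,\Lambda$, with $\delta=c_N/(2\,C_N)$. Since $w$ is increasing and convex, $w(S)$ has measure at least $\delta^{N/2}\,n$. Hence the integer part $k$ of $w(\mu)$ takes at least $\delta^{N/2}\,n$ values, as $\mu$ ranges over $S$.

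By \eqref{iso}, we have $c_N\,Y\ge2$ if $n\ge n_N$. For $\mu\in S$ we then get $0\le\cN_\Omega(\mu)\le w(\mu)-1<k$. Therefore $k\ge1$ and $\lambda_k(\Omega)\ge\mu\ge w^{-1}(k)$, which is \eqref{polya}.
\end{proof}

\begin{theorem}
\label{teo:neumann}
Let $\Omega\subseteq\R^N$ be an open bounded Lipschitz set. The counting function of its Neumann-Laplacian satisfies
\[
\cN^{\,\rm Neu}_\Omega(\Lambda)=\rho_N\,|\Omega|\,\Lambda^\frac N2+O\big(\Lambda^\frac{N-1}2\big),\qquad\text{as }\Lambda\to+\infty.
\]
\end{theorem}
\begin{proof}
Since $\cN_\Omega^{\,\rm Neu}\ge\cN_\Omega$, only the upper bound is needed. In this proof the constants may depend on $\Omega$. Let $r=1/\sqrt\Lambda\le1$. For $u\in W^{1,2}(\Omega)$, we set
\[
\vartheta=\frac\pi2\,\min\left\{\frac{\dist(\cdot,\partial\Omega)}r,1\right\},\qquad u_1=u\,\sin\vartheta\in W^{1,2}_0(\Omega),\qquad u_2=u\,\cos\vartheta.
\]
Then $u_2$ vanishes outside $\Omega_r$ and $|\nabla\vartheta|^2\le3\,\Lambda\,1_{\Omega_r}$. Therefore
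\[
\int_\Omega\Big[|\nabla u|^2-\Lambda\,u^2\Big]dx\ge\int_\Omega\Big[|\nabla u_1|^2-\Lambda\,(1+3\cdot1_{\Omega_r})\,u_1^2\Big]dx+\int_\Omega\Big[|\nabla u_2|^2-4\,\Lambda\,u_2^2\Big]dx.
\]
By the min-max principle, it is sufficient to count the linear conditions which make both terms on the right-hand side nonnegative.

For the first term, we dilate by $\sqrt\Lambda$ and use Theorem \ref{teo:well} with $T=14$. We take $(U,W)$ equal to $(0,0)$, $(1/2,-3)$ and $(1,4)$ on the dilates of $\Omega\setminus\Omega_r$, $\Omega_r$ and $\R^N\setminus\Omega$, respectively. Since $M(U)\le\Lambda^{N/2}\,|\Omega_{2r}|$, the number of conditions is
\[
n(W)\le\rho_N\,|\Omega|\,\Lambda^\frac N2+C\,\Lambda^\frac{N-1}2.
\]

For the second term, let $\mathcal E:W^{1,2}(\Omega)\to W^{1,2}(\R^N)$ be a bounded linear extension operator. We cover $\Omega_r$ by at most $C_\delta\,r^{1-N}$ cubes from a grid of side $\delta\,r$, and require $\mathcal Eu_2$ to have zero mean on each of them. Poincar\'e's inequality gives
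\[
\int_\Omega u_2^2\,dx\le C\,\delta^2\,r^2\int_\Omega\Big[|\nabla u_2|^2+u_2^2\Big]dx.
\]
If $\delta$ is fixed so that $C\,\delta^2\le1/5$, the second term is nonnegative. This takes $O(\Lambda^{(N-1)/2})$ further conditions.
\end{proof}

\appendix

\section{Two counter-examples}
\label{sec:A}
In both examples, $Q=(0,1)^N$.

\begin{example}[Failure of the lower bound with $|\Omega_r|$]
For $r>0$, let $Z\subseteq Q$ be a finite set such that every point of $Q$ is within distance $r$ from $Z$, and let $\Omega=Q\setminus Z$. Then $|\Omega_r|=1$. Finite sets have zero capacity, so $\Omega$ and $Q$ have the same spectrum. By Corollary 1, for $\Lambda=r^{-2}$ we get
\[
\sup_{\mu\le\Lambda}|\cR_\Omega(\mu)|\le C\,r\,\Lambda^\frac N2\,|\Omega_r|.
\]
As $r$ is arbitrary, $\cV_\Omega(r)$ cannot be replaced by $|\Omega_r|$ in the lower bound.
\end{example}

\begin{example}[Failure of the upper bound with the Lebesgue measure]
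Let $\Omega$ be obtained by removing from $Q$ the hyperplanes $\{x_1=j/n\}$, for $j=1,\dots,n-1$. Then $\lambda_1(\Omega)>\pi^2n^2$, and thus $\cR_\Omega(\Lambda)=\rho_N\,\Lambda^{N/2}$ for $\Lambda=n^2$. On the other hand, for $r=1/n$ we have
\[
\int_\Omega\frac{|B_r(x)\setminus\Omega|}{|B_r|}\,dx\le|Q_r|\le\frac{2\,N}n,
\]
where $Q_r$ is the boundary layer of $Q$. Hence capacity cannot be replaced by measure in the upper bound.
\end{example}

\end{document}
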